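\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\meas}{meas}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\bxi}{{\boldsymbol{\xi}}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}

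\title{Prime values of many bilinear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Bateman--Horn asymptotic, with an error term saving any power of the logarithm, for every finite family of pairwise non-proportional integer bilinear forms of rank at least $3$. The number of forms is unrestricted, even when there are only six variables. The same holds for any number of polynomials of any degrees that are linear in a common block of variables, under a rank condition that involves one polynomial at a time. The proof rests on an inverse theorem that controls such systems by Gowers norms, which we obtain from a concatenation argument and a Weyl-type inequality for the kernels of the polynomials.
\end{abstract}

\section{Introduction}

The Bateman--Horn conjecture \cite{BH62} predicts how often several irreducible polynomials take prime values at the same time. Its version in many variables is recorded in \cite[Conjecture A.3]{DS19}. Let $F_1,\ldots,F_k\in\Z[x_1,\ldots,x_n]$, and set
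$$\gamma_p:=\Big(1-\frac1p\Big)^{-k}\,\frac{\#\{x\in\F_p^n: F_1(x)\cdots F_k(x)\neq0\}}{p^n}.$$
Extend the von Mangoldt function $\Lambda$ and the M\"obius function $\mu$ to even functions on $\Z$ vanishing at $0$. We say that $F_1,\ldots,F_k$ \emph{satisfy the Bateman--Horn asymptotic} if $\prod_p\gamma_p$ converges absolutely and
\begin{equation}\label{eq:BH}
\sum_{x\in\CK\cap\Z^n}\prod_{i=1}^k\Lambda(F_i(x))=\vol(\CK)\prod_p\gamma_p+O_{F_1,\ldots,F_k,A}\Big(\frac{N^n}{(\log N)^A}\Big)
\end{equation}
for all $A>0$, all $N\geq3$ and all convex sets $\CK\subseteq[-N,N]^n$.

For polynomials of degree $1$ with pairwise non-proportional linear parts, the asymptotic is due to Green, Tao and Ziegler \cite{GT10,GTZ12}, and the error term is due to Leng \cite{Leng}. A striking feature of their theorem is that $k$ can be arbitrarily large while $n$ stays equal to $2$. The circle method, which is the usual tool in higher degree, has no such feature: it needs $n$ to grow with $k$. Our main result shows that bilinear forms behave in this respect like linear ones.

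\begin{theorem}\label{thm:bilinear}
Let $B_1,\ldots,B_k$ be pairwise non-proportional integer bilinear forms in $u\in\Z^r$ and $w\in\Z^s$, each having a matrix of rank at least $3$. Then $B_1,\ldots,B_k$ satisfy the Bateman--Horn asymptotic. This remains true if any of the coordinate functions $u_1,\ldots,u_r,w_1,\ldots,w_s$ are added to the list.
\end{theorem}

For example, take $r=s=3$ and the forms $u^{T}Mw$, where $M$ runs over any finite set of invertible integer matrices with top left entry $1$. All of these forms equal $1$ at $u=w=(1,0,0)$, so $\prod_p\gamma_p>0$. No independence beyond pairwise non-proportionality is assumed, and indeed any ten of these forms are linearly dependent.

The first assertion of Theorem \ref{thm:bilinear} is a special case of a result in all degrees. The \emph{Birch rank} of a form $G$ in $n$ variables is
$$\mathfrak r(G):=n-\dim\{x\in\C^n:\nabla G(x)=0\}.$$
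For a bilinear form, this is twice the rank of the matrix.

\begin{definition}\label{def:regular}
Let $n=r+s$ and $x=(u,w)$. Consider polynomials
$$F_i(u,w)=P_i(u,w)+c_i(u),\qquad P_i(u,w)=a_i(u)\cdot w\qquad(1\leq i\leq k),$$
where $0\neq a_i\in\Z[u]^s$, $c_i\in\Z[u]$ and $\deg c_i\leq d_i:=\deg P_i$. Let $G_i$ be the homogeneous part of $P_i$ of degree $d_i$. We call $F_1,\ldots,F_k$ a \emph{regular block-linear system} if
\begin{enumerate}
\item no two of $G_1,\ldots,G_k$ are proportional, and
\item $\mathfrak r(G_i)\geq6$ whenever $d_i=2$, and $\mathfrak r(G_i)>3(d_i-1)^22^{d_i-1}$ whenever $d_i\geq3$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
Every regular block-linear system satisfies the Bateman--Horn asymptotic.
\end{theorem}

The rank condition does not involve $k$ or any linear combinations of the $G_i$. Theorem \ref{thm:main} applies, in particular, to any number of pairwise non-proportional $d$-linear forms of Birch rank greater than $3(d-1)^22^{d-1}$. The implied constant in \eqref{eq:BH} is ineffective because of Siegel's theorem.

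The analytic core of the paper is an inverse theorem for arbitrary bounded functions. Fix an integer $C_0$ such that $|F_i|\leq X_i:=C_0N^{d_i}$ on $[-N,N]^n$ for all $i$ and all $N\geq1$. The Gowers norms below are unnormalized (see Section \ref{S:prelim}).

\begin{theorem}[Inverse theorem for block-linear systems]\label{thm:inverse}
Let $F_1,\ldots,F_k$ be a regular block-linear system, and let $1\leq i\leq k$. There are $t,C\geq2$, depending only on the system, such that the following holds. Let $N\geq3$ be an integer, let $\delta\in(0,1/2)$, let $\CK\subseteq[-N,N]^n$ be convex, and let $f_0:\Z^r\to\C$ and $f_1,\ldots,f_k:\Z\to\C$ be $1$-bounded. If
$$\Big|\sum_{(u,w)\in\CK\cap\Z^n}f_0(u)\prod_{j=1}^kf_j(F_j(u,w))\Big|\geq\delta N^n,$$
then
$$\|f_i1_{[-X_i,X_i]}\|_{U^t}^{2^t}\geq(\delta/\log N)^{C}X_i^{t+1}.$$
\end{theorem}

It also yields the corresponding cases of Chowla's conjecture for the M\"obius function.

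\begin{corollary}\label{cor:chowla}
For every regular block-linear system, every $A>0$ and every convex $\CK\subseteq[-N,N]^n$, we have
$$\sum_{x\in\CK\cap\Z^n}\mu(F_1(x))\cdots\mu(F_k(x))\ll_{F_1,\ldots,F_k,A}\frac{N^n}{(\log N)^A}.$$
\end{corollary}

We now place these results among earlier ones. For a single polynomial of degree $d$, Destagnol and Sofos \cite{DS19} proved the conjecture when the leading form has Birch rank at least $\max(4,(d-1)2^{d-1}+1)$. Their condition is weaker than ours, so the content of our theorems lies in the case $k\geq2$. Single polynomials of special shape were treated by Friedlander and Iwaniec \cite{FI98}, Heath-Brown \cite{HB01}, and Kotsovolis and Woo \cite{KW23}, among others.

Less is known about systems. Tao and Ziegler \cite{TZ18} and Matthiesen, Ter\"av\"ainen and Wang \cite{MTW24} obtained asymptotics for translation-invariant patterns $x+Q_1(y),\ldots,x+Q_k(y)$. Green and Sawhney \cite{GS24} handled the triple $x$, $y$, $x^2+my^2$; see Achenjang and Woo \cite{AW26} for further work on linear forms together with one quadratic form. The closest precedent for Theorem \ref{thm:inverse} is the treatment of Type II sums in \cite{GS24}. There, concatenation gives Gowers norm control for the two bilinear forms that describe multiplication in a quadratic ring. Our argument follows the same outline, but it has to remove arbitrarily many functions.

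For fixed $u$, a block-linear system is a system of affine forms in $w$. Infinitely many prime tuples can therefore often be produced by freezing $u$ and quoting \cite{GT10,GTZ12}. The asymptotic \eqref{eq:BH} is a different matter, because for typical $u$ the coefficients are at least as large as the variables. Bienvenu \cite{Bie17} allowed coefficients of polylogarithmic size in the linear theory, and Shao and Ter\"av\"ainen \cite{ST21} allowed almost all moduli up to a small power. Grimmelt and Ter\"av\"ainen \cite{GrT26} have studied linear configurations with random coefficients in dense sets and in the primes.

\subsection{Future directions}
Our method does not reach bilinear forms of rank $2$. If $r=s=2$ and $u$ is typical, then the integer vectors $v\neq0$ with $B_j(u,v)=0$ have length $\gg N$, which leaves no room to average along them. It would also be interesting to replace the exponential rank bound in Definition \ref{def:regular} by a linear one. Pairs such as $B$, $B+2$ are excluded by our hypotheses, and an asymptotic for them would require progress on twin primes.

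\section{Proof strategy}

We compare the left-hand side of \eqref{eq:BH} with the same sum for the Cram\'er model $\Lambda^\sharp$, which can be evaluated by a sieve. By work of Leng, every Gowers norm of $\Lambda-\Lambda^\sharp$ saves an arbitrary power of the logarithm. So the real task is Theorem \ref{thm:inverse}. We sketch its proof for bilinear forms and $i=1$.

Fix $u$ and $j\neq1$. Translating $w$ by a vector $v$ with $B_j(u,v)=0$ preserves $f_j(B_j(u,w))$, and it shifts the argument of $f_1$ by $B_1(u,v)$. Such translations commute, and their effects on $B_1$ add up. The Cauchy--Schwarz inequality therefore removes all the functions other than $f_1$. What remains is a box norm of $f_1$ along the distributions $\nu_{j,u}$ of the shifts $B_1(u,v)$. Each $\nu_{j,u}$ involves just two of the forms, and this is why the number of forms does not matter.

The measure $\nu_{j,u}$ need not resemble the uniform measure on an interval of length $N^2$, and it may have large Fourier coefficients at many frequencies. We show that these frequencies move with $u$: the average of $|\widehat{\nu_{j,u}}(\theta)|^2$ over $u$ is small unless $\theta$ is close to a rational with small denominator (Proposition \ref{prop:weyl}). Consequently a convolution of boundedly many independent copies of $\nu_{j,u}$ is nearly flat. A concatenation argument (Proposition \ref{prop:concat}) replaces each $\nu_{j,u}$ by such convolutions, and this turns the averaged box norm into a Gowers norm.

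The Fourier estimate is the most delicate step. Detecting the condition $B_j(u,v)=0$ by an integral leads to the exponential sums with phase $\theta B_1+\beta B_j$. We must integrate them over $\beta$ with $\theta$ fixed, and without assumptions on the pencil spanned by the two forms. In degree at least $3$, we compare two values of $\beta$ so as to cancel $\theta$. This loses a square root, which is too costly for bilinear forms of rank $3$. In that case we shrink the range of $u$ to $N^{3/4}$ and then eliminate $\beta$ by means of a $2\times2$ minor.

\subsection{Organization of the paper}
Section \ref{S:prelim} sets up notation and states the results that we quote. Section \ref{S:control} reduces Theorem \ref{thm:inverse} to Propositions \ref{prop:weyl} and \ref{prop:concat}, which are proved in Sections \ref{S:fourier} and \ref{S:concat}. Section \ref{S:finish} contains the deductions of Theorems \ref{thm:bilinear} and \ref{thm:main} and of Corollary \ref{cor:chowla}. The appendices supply the standard material on exponential sums and on the Cram\'er model.

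\section{Definitions and preliminaries}\label{S:prelim}

\subsection{Basic notation}
We write $e(\theta)=e^{2\pi i\theta}$, $\|\theta\|$ for the distance from $\theta$ to $\Z$, $|\cdot|$ for the supremum norm of a vector, and $\CC$ for complex conjugation. Sums over boxes and convex sets run over integer points, and boxes are axis-parallel. A function is \emph{$1$-bounded} if its modulus is at most $1$. For a finitely supported measure $\nu$ on $\Z$, we put $\widehat\nu(\theta)=\sum_h\nu(h)e(\theta h)$. Implied constants may depend on the fixed polynomials under discussion.

\subsection{Box norms}
Let $\Delta_hf(y):=f(y)\overline{f(y+h)}$ and $\Delta_{\bh}:=\Delta_{h_1}\cdots\Delta_{h_m}$. For $t\geq2$, the Gowers norm of a finitely supported $f:\Z\to\C$ is given by
$$\|f\|_{U^t}^{2^t}:=\sum_{y\in\Z,\;\bh\in\Z^t}\Delta_\bh f(y).$$
Let $\CF_X$ be the class of $1$-bounded functions supported on at most $X$ consecutive integers. It is closed under translations and under $\Delta_h$. If $\nu$ is a probability measure, let $\widetilde\nu$ be the law of the difference of two independent samples from $\nu$. For $f\in\CF_X$, set
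$$[f]_{\nu_1,\ldots,\nu_m}:=\frac1X\sum_y\E_{h_j\sim\widetilde\nu_j}\Delta_\bh f(y),\qquad [f]_t:=\frac{\|f\|_{U^t}^{2^t}}{X^{t+1}}.$$
These quantities lie in $[0,1]$ for $m\geq1$. For the empty list of measures, the first one is $X^{-1}\sum_yf(y)$.

We use the Cauchy--Schwarz inequality in the following familiar form (see \cite[Appendix B]{GT10}). Let $h_1,\ldots,h_m$ be independent samples from $\nu_1,\ldots,\nu_m$, or functions of independent random variables $v_1,\ldots,v_m$ with these laws. Let $f$ be $1$-bounded, and let $b_j$ be a $1$-bounded function of the underlying variables that does not depend on the $j$-th one. Then
\begin{equation}\label{eq:box}
\Big|\E f(y+h_1+\cdots+h_m)\prod_{j=1}^mb_j\Big|^{2^m}\leq g(y):=\E_{h_j^0,h_j^1\sim\nu_j}\prod_{\omega\in\{0,1\}^m}\CC^{\omega_1+\cdots+\omega_m}f\Big(y+\sum_jh_j^{\omega_j}\Big).
\end{equation}
Here $0\leq g\leq1$, and $\sum_yg(y)=X[f]_{\nu_1,\ldots,\nu_m}$ when $f\in\CF_X$.

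\subsection{Exponential sums}
The next three lemmas are classical in substance. They are justified in Appendix \ref{A:weyl}.

\begin{lemma}[Weyl's inequality]\label{L:weyl}
Let $\phi(x)=\sum_\bm\alpha_\bm x^\bm$ be a real polynomial of bounded degree in $n$ variables, let $\CK\subseteq[-M,M]^n$ be convex, and let $\eta\in(0,1/2)$. If $|\sum_{x\in\CK}e(\phi(x))|\geq\eta M^n$, then there is a positive integer $q\ll\eta^{-O(1)}$ such that
$$\|q\alpha_\bm\|\ll\eta^{-O(1)}M^{-(m_1+\cdots+m_n)}\qquad\text{for all }\bm\neq0.$$
\end{lemma}

For a real form $G$ of degree $d\geq2$ in $n$ variables and $M\geq1$, let
$$W_M(G):=\sup_{\CB,\phi}\,M^{-n}\Big|\sum_{x\in\CB}e(G(x)+\phi(x))\Big|.$$
The supremum is over boxes $\CB$ with sides of length at most $2M$ and real polynomials $\phi$ of degree less than $d$. Write $\partial_h$ for the derivative in the direction $h$, and put $G^{(l)}(h_1,\ldots,h_{d-1}):=\partial_{h_1}\cdots\partial_{h_{d-1}}\partial G/\partial x_l$. This is a multilinear form.

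\begin{lemma}[Differencing and shrinking]\label{L:shrink}
For $1\leq Y\leq M$, we have
$$W_M(G)^{2^{d-1}}\ll\frac{(\log3M)^n}{Y^{n(d-1)}}\,\#\Big\{\bh\in([-Y,Y]^n)^{d-1}:\|G^{(l)}(\bh)\|<\frac{Y^{d-1}}{M^d}\text{ for all }l\Big\},$$
where the implied constant depends only on $n$ and $d$.
\end{lemma}

\begin{lemma}[Birch's estimate]\label{L:birch}
Let $G\neq0$ be an integer form of degree $d\geq2$, and put $\kappa(G):=\mathfrak r(G)/((d-1)2^{d-1})$. If $W_M(\beta G)\geq\lambda>0$, then there is a positive integer $q$ with
$$q\ll Q,\qquad\|q\beta\|\ll QM^{-d},\qquad\text{where }Q:=\big((\log3M)^n/\lambda\big)^{1/\kappa(G)}.$$
Hence
\begin{equation}\label{eq:level}
\meas\{\beta\in\R/\Z:W_M(\beta G)\geq\lambda\}\ll(\log3M)^{O(1)}\lambda^{-2/\kappa(G)}M^{-d}.
\end{equation}
\end{lemma}

In a regular block-linear system, $\kappa_i:=\kappa(G_i)$ satisfies
\begin{equation}\label{eq:kappa}
\kappa_i\geq3\quad\text{if }d_i=2,\qquad\kappa_i>3(d_i-1)\geq6\quad\text{if }d_i\geq3.
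\end{equation}
A product of two nonconstant forms has Birch rank at most $2$, so every $G_i$ is irreducible.

\subsection{Uniformity of the primes}
For large $X$, let $z(X):=\exp((\log X)^{1/10})$, and define the Cram\'er model
$$\Lambda_X^\sharp(y):=\prod_{p<z(X)}\Big(1-\frac1p\Big)^{-1}1_{p\nmid y}.$$
It is even, vanishes at $0$, and is $O(\log X)$.

\begin{theorem}[Leng]\label{thm:leng}
For all $t\geq2$ and $A>0$,
$$\|\mu1_{[1,X]}\|_{U^t}^{2^t}+\|(\Lambda-\Lambda_X^\sharp)1_{[1,X]}\|_{U^t}^{2^t}\ll_{t,A}\frac{X^{t+1}}{(\log X)^A}.$$
\end{theorem}

This is \cite[Theorem 6]{Leng}, which relies on the inverse theorem of Leng, Sah and Sawhney \cite{LSS24}, with the Siegel correction removed by \cite[Theorem 2.5]{TT21} and Siegel's theorem; see \cite[Section 4]{MTW24}. By reflection and the triangle inequality, the same bound holds with $[-X,X]$ in place of $[1,X]$.

\section{Gowers norm control}\label{S:control}

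In this section and the next, we fix a regular block-linear system and an index $i$. We also put $P_0:=0$ and $d_0:=0$. Let $\eps\in(0,1]$, $H:=\lceil\eps N\rceil$ and $\CL:=(\log N)/\eps$. We write $Y\lesssim Z$ for $Y\ll\CL^{O(1)}Z$. The symbol $\E_u$ denotes the average over the integer points of $[-N,N]^r$.

Let $\psi$ be the law of $v-v'$, where $v,v'$ are independent and uniform in $V:=\{0,\ldots,H-1\}^s$. It is supported on vectors of size at most $\eps N$. For $|u|\leq N$, the form $P_j(u,\cdot)$ takes $O(N^{d_j})$ values on $V$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:pu}
p_{j,u}:=\psi\{v:P_j(u,v)=0\}\gg N^{-d_j}.
\end{equation}
For $j\in\{0,\ldots,k\}\setminus\{i\}$, let $\pi_{j,u}$ be $\psi$ conditioned on the event $P_j(u,v)=0$. The \emph{kernel measure} $\nu_{j,u}$ is the law of $P_i(u,v)$ for $v\sim\pi_{j,u}$.

\begin{proposition}[Weyl inequality for kernel measures]\label{prop:weyl}
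Let $j\neq i$, $\theta\in\R/\Z$ and $\eta\in(0,1]$. If $\E_u|\widehat{\nu_{j,u}}(\theta)|^2\geq\eta$, then there is a positive integer $q\lesssim\eta^{-O(1)}$ with $\|q\theta\|\lesssim\eta^{-O(1)}N^{-d_i}$.
\end{proposition}

\begin{proposition}[Concatenation]\label{prop:concat}
Let $m,\ell,C\geq1$ be integers, with $\ell$ a power of $2$. There are $t\geq2$ and $C'\geq1$, depending only on $m,\ell,C$, such that the following holds. Let $D\geq1$, let $u$ be a random variable with finite range, and let $\nu_{1,u},\ldots,\nu_{m,u}$ be probability measures on $[-CX,CX]\cap\Z$ satisfying
\begin{equation}\label{eq:moment}
\int_0^1\Big(\E_u|\widehat{\nu_{j,u}}(\theta)|^2\Big)^\ell\,d\theta\leq\frac DX\qquad\text{for all }j.
\end{equation}
Then every $f\in\CF_X$ satisfies
$$\Big(\E_u[f]_{\nu_{1,u},\ldots,\nu_{m,u}}\Big)^{C'}\leq C'D^{C'}[f]_t.$$
\end{proposition}

We also need to know that $F_i(u,\cdot)$ is well spread for typical $u$.

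\begin{lemma}\label{L:collision}
Let $\chi(u)$ be the probability that $F_i(u,w)=F_i(u,w')$, where $w,w'$ are independent uniform integer points of $[-N,N]^s$. Then $\E_u\chi(u)\ll(\log N)^{O(1)}N^{-d_i}$.
\end{lemma}

\begin{proof}
This is clear if $d_i=1$. Otherwise, note that $P_i(u,w')$ has degree less than $d_i$ in $u$ for fixed $w'$. Therefore
$$\E_u\chi(u)=\E_{w'}\int_0^1\E_{u,w}e\big(\beta P_i(u,w)-\beta P_i(u,w')\big)\,d\beta\ll\int_0^1W_N(\beta G_i)\,d\beta.$$
Now integrate \eqref{eq:level} over $0<\lambda\ll1$, using $\kappa_i\geq3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inverse} assuming Propositions \ref{prop:weyl} and \ref{prop:concat}]
We may assume that $f_i$ vanishes outside $[-X_i,X_i]$, so that $f_i\in\CF_X$ with $X:=2X_i+1$. Let $J:=\{0,\ldots,k\}\setminus\{i\}$, a set of size $k$.

For each $u$, the slice $\{w:(u,w)\in\CK\}$ is convex. Translating it by an integer vector $v$ adds or removes $O(|v|N^{s-1})$ lattice points. Take $\eps$ to be a small constant times $\delta$. For each $u$, translate $w$ by $\sum_{j\in J}v_j$, where the $v_j\sim\pi_{j,u}$ are independent. The triangle inequality then gives
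$$\E_u\E_{|w|\leq N}\Big|\E_{v_j\sim\pi_{j,u}}\prod_{l=1}^kf_l\Big(F_l(u,w)+\sum_{j\in J}P_l(u,v_j)\Big)\Big|\gg\delta.$$
For $l\neq i$, the $l$-th factor does not depend on $v_l$, since $P_l(u,v_l)=0$. Let $g_u$ be the function in \eqref{eq:box} associated with $f_i$ and the measures $(\nu_{j,u})_{j\in J}$. By \eqref{eq:box}, H\"older's inequality, and the Cauchy--Schwarz inequality in the value $y=F_i(u,w)$ and then in $u$,
$$\delta^{2^k}\ll\E_u\E_{|w|\leq N}g_u(F_i(u,w))\leq\Big(\E_u\chi(u)\Big)^{1/2}\Big(\E_u\sum_yg_u(y)^2\Big)^{1/2}.$$
Since $0\leq g_u\leq1$, Lemma \ref{L:collision} yields
\begin{equation}\label{eq:avgbox}
\E_u[f_i]_{(\nu_{j,u})_{j\in J}}\gtrsim1.
\end{equation}

By Proposition \ref{prop:weyl}, the set of $\theta$ with $\E_u|\widehat{\nu_{j,u}}(\theta)|^2\geq\eta$ has measure $\lesssim\eta^{-O(1)}/X$. Integrating over $\eta$, we see that \eqref{eq:moment} holds with $D\lesssim1$ once $\ell$ is a sufficiently large constant. The kernel measures are supported on integers of size $O(X)$. Hence Proposition \ref{prop:concat} and \eqref{eq:avgbox} give $[f_i]_t\gtrsim1$, which is the theorem.
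\end{proof}

\section{Fourier analysis of the kernel measures}\label{S:fourier}

This section proves Proposition \ref{prop:weyl}. We abbreviate
$$(P,G,d):=(P_i,G_i,d_i),\qquad(P',G',d'):=(P_j,G_j,d_j).$$
Call $\theta$ \emph{major} if it satisfies the conclusion of the proposition. We may assume that $N$ exceeds any given constant times any given power of $\CL/\eta$, since otherwise $\theta$ is major with $q=1$.

\subsection{Preliminary reductions}
We have
\begin{align*}
p_{j,u}\,\widehat{\nu_{j,u}}(\theta)&=\sum_{v:\,P'(u,v)=0}\psi(v)e(\theta P(u,v))\\
&=\int_0^1\Big|\E_{v\in V}e\big(\theta P(u,v)+\beta P'(u,v)\big)\Big|^2d\beta.
\end{align*}
In particular $0\leq\widehat{\nu_{j,u}}(\theta)\leq1$. The hypothesis and \eqref{eq:pu} thus imply that
\begin{equation}\label{eq:start}
\eta\ll N^{d'}\E_u\sum_{v:\,P'(u,v)=0}\psi(v)e(\theta P(u,v)).
\end{equation}
Note that $\psi$ is an average of the uniform measures on the boxes $V-v'\subseteq[-N,N]^s$.

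Suppose first that $d'\leq1$. Then the condition $P'(u,v)=0$ defines a lattice $\Gamma$ of rank $s-d'$ that does not depend on $u$. By \eqref{eq:start}, for some $v'$ we have
$$\Big|\sum_{|u|\leq N}\sum_{v\in\Gamma\cap(V-v')}e(\theta P(u,v))\Big|\gtrsim\eta N^{n-d'}.$$
The form $G$ does not vanish identically on $\Z^r\times\Gamma$. This is clear if $d'=0$, and if $d'=1$ it holds because $G$ is irreducible and not proportional to $G'$. Pass to a basis of $\Gamma$ and apply Lemma \ref{L:weyl} to a nonzero coefficient of degree $d$. This shows that $\theta$ is major.

From now on $d'\geq2$. Define
$$S(\beta):=\max_{\CB\subseteq[-N,N]^n}N^{-n}\Big|\sum_{x\in\CB}e\big(\theta P(x)+\beta P'(x)\big)\Big|,\qquad\sigma:=\sup_\beta S(\beta),$$
where $\CB$ ranges over boxes. Then \eqref{eq:start} gives
\begin{equation}\label{eq:int}
\eta\lesssim N^{d'}\int_0^1S(\beta)\,d\beta.
\end{equation}

\begin{lemma}\label{L:sup}
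If $\sigma\gtrsim\eta^{O(1)}$, then $\theta$ is major.
\end{lemma}

\begin{proof}
Write $P_\bm$ and $P'_\bm$ for the coefficients of $x^\bm$. By Lemma \ref{L:weyl}, there are $\beta$ and $q\lesssim\eta^{-O(1)}$ such that
$$\|q(\theta P_\bm+\beta P'_\bm)\|\lesssim\eta^{-O(1)}N^{-d}$$
for every monomial of degree at least $d$. If $d'<d$, we are done on choosing a monomial of $G$. If $d'\geq d$, there are two monomials of degree at least $d$ with $P_\bm P'_{\bm'}-P_{\bm'}P'_\bm\neq0$. For $d'=d$ this is the non-proportionality of $G$ and $G'$, and for $d'>d$ we can take one monomial from each. Eliminating $\beta$ between the two inequalities proves the lemma.
\end{proof}

\subsection{The cases other than $d=d'=2$}
In each of the following cases, we bound the level sets of $S$ and then use
$$\int_0^1S(\beta)\,d\beta=\int_0^\sigma\meas\{S\geq\lambda\}\,d\lambda.$$

\smallskip
\textbf{Case 1: $d<d'$.}
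Here $\theta P$ is a lower-order term, so $S(\beta)\leq W_N(\beta G')$. By \eqref{eq:level} and \eqref{eq:kappa},
\begin{equation}\label{eq:23}
\meas\{S\geq\lambda\}\lesssim\lambda^{-2/3}N^{-d'}.
\end{equation}
Now \eqref{eq:int} gives $\eta\lesssim\sigma^{1/3}$, and Lemma \ref{L:sup} applies.

\smallskip
\textbf{Case 2: $d=d'\geq3$.}
We use the repulsion argument of Rydin Myerson \cite{RM18}. Suppose that $S(\beta),S(\beta')\geq\lambda$, as witnessed by boxes $\CB,\CB'$. Multiply the first sum by the conjugate of the second, and write the second variable as $x+y$. For some $y$ we get
$$\Big|\sum_{x\in\CB\cap(\CB'-y)}e\big(\theta P(x)-\theta P(x+y)+\beta P'(x)-\beta'P'(x+y)\big)\Big|\gg\lambda^2N^n.$$
The phase is $(\beta-\beta')G'(x)$ plus terms of degree less than $d$. Hence $W_N((\beta-\beta')G')\gg\lambda^2$. Fixing $\beta'$ and using \eqref{eq:level}, we find that $\meas\{S\geq\lambda\}\lesssim\lambda^{-4/\kappa_j}N^{-d'}$. As $\kappa_j>6$, this implies \eqref{eq:23}, and we conclude as in Case 1.

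\smallskip
\textbf{Case 3: $d>d'$.}
In the spirit of Browning and Heath-Brown \cite{BHB17}, we pass to progressions on which the phase of higher degree is harmless. By \eqref{eq:int} and the largeness of $N$, we have $\sigma>N^{-d}$. Also $\sigma\leq W_N(\theta G)$. Lemma \ref{L:birch} therefore gives
$$\theta=\frac aq+\tau,\qquad1\leq q\leq Q,\qquad|\tau|\leq\frac Q{qN^d},\qquad Q\lesssim\sigma^{-1/\kappa_i}.$$
Since $d\geq3$, \eqref{eq:kappa} shows that $Q\lesssim N^{1/2}$. In particular $Q\leq N$. Put $M:=\lfloor N/Q\rfloor$.

The integer points of any box in $[-N,N]^n$ can be partitioned into $O((N/M)^n)$ sets of the form $\{x_0+qy:y\in\CB_0\}$, where $|x_0|\leq N$ and $\CB_0\subseteq[0,M)^n$ is a box. On each of them, $e(aP/q)$ is constant. The partial derivatives of $y\mapsto\tau P(x_0+qy)$ of any order $m\geq1$ are
$$\ll|\tau|q^mN^{d-m}\leq(Q/N)^m\leq M^{-m},$$
so the factor $e(\tau P)$ can be removed by partial summation. Finally, $\beta P'(x_0+qy)$ equals $q^{d'}\beta G'(y)$ plus terms of lower degree. It follows that
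$$S(\beta)\ll W_M(q^{d'}\beta G').$$
Multiplication by $q^{d'}$ preserves the measure on $\R/\Z$, so \eqref{eq:level} gives $\meas\{S\geq\lambda\}\lesssim\lambda^{-2/3}M^{-d'}$. By \eqref{eq:int},
$$\eta\lesssim\sigma^{1/3}Q^{d'}\lesssim\sigma^{1/3-d'/\kappa_i}.$$
The exponent is a positive constant, because $\kappa_i>3(d-1)\geq3d'$. Lemma \ref{L:sup} applies again.

\subsection{The bilinear case}
It remains to treat $d=d'=2$. Write $G(u,v)=a(u)\cdot v$ and $G'(u,v)=b(u)\cdot v$, where $a,b:\Z^r\to\Z^s$ are linear and $b$ has rank $\rho\geq3$. Put
$$Y:=N^{3/4},\qquad\zeta:=Y/N^2.$$

\smallskip
\textbf{Step 1: Shrinking.}
Apply Lemma \ref{L:shrink} to $\theta G+\beta G'$. Each partial derivative of a bilinear form involves only $u$ or only $v$, so the count in that lemma factorizes. We obtain $S(\beta)^2\lesssim R(\beta)R^*(\beta)$, where
$$R(\beta):=Y^{-r}\#\{|u|\leq Y:\|\theta a_l(u)+\beta b_l(u)\|<\zeta\text{ for all }l\}$$
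and $R^*$ is the same expression for the transposed forms. Thus $S\lesssim R+R^*$. The argument below applies equally to the transposes, so by \eqref{eq:int} we may assume that
\begin{equation}\label{eq:R}
\eta\lesssim N^2Y^{-r}\sum_{|u|\leq Y}\meas(I_u),\qquad I_u:=\{\beta:\|\theta a_l(u)+\beta b_l(u)\|<\zeta\text{ for all }l\}.
\end{equation}
The $u$ with $b(u)=0$ contribute $O(N^2Y^{-3})=O(N^{-1/4})$, and we discard them.

\smallskip
\textbf{Step 2: Eliminating $\beta$.}
Some minor $D(u):=a_l(u)b_{l'}(u)-a_{l'}(u)b_l(u)$ is a nonzero quadratic form. Indeed, $b$ has two non-proportional entries, so by unique factorization the vanishing of all the minors would make $a$ a scalar multiple of $b$. If $I_u\neq\emptyset$, then eliminating $\beta$ gives
\begin{equation}\label{eq:rec}
\|\theta D(u)\|\ll Y\zeta=N^{-1/2}.
\end{equation}

Let $b(u)\neq0$, and let $g(u)$ be the greatest common divisor of its entries. If $\beta$ is a difference of two elements of $I_u$, then $\beta b(u)=\bm+O(\zeta)$ for some $\bm\in\Z^s$. The $2\times2$ minors formed from $\bm$ and $b(u)$ are integers of size $O(Y\zeta)$, so they vanish. Hence $\bm$ is an integer multiple of $b(u)/g(u)$, and $\beta$ lies within $O(\zeta/|b(u)|)$ of a multiple of $1/g(u)$. This proves that
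\begin{equation}\label{eq:Iu}
N^2\meas(I_u)\ll Yg(u)/|b(u)|.
\end{equation}
Each value of $b$ is taken by $O(Y^{r-\rho})$ vectors $|u|\leq Y$. Write $b(u)=gb_0$, where $b_0$ is an integer point of the $\rho$-dimensional space spanned by the image of $b$. Since $\rho\geq3$,
$$Y^{-r}\sum_{\substack{|u|\leq Y\\b(u)\neq0}}\frac{Y^2g(u)^2}{|b(u)|^2}\ll Y^{2-\rho}\sum_{g\ll Y}\ \sum_{0<|b_0|\ll Y/g}\frac1{|b_0|^2}\ll\sum_{g\ll Y}g^{2-\rho}\ll\log N.$$
Combine this with \eqref{eq:R}, \eqref{eq:Iu} and the Cauchy--Schwarz inequality. We conclude that \eqref{eq:rec} holds for a proportion $\eta_1\gtrsim\eta^2$ of the integer vectors $|u|\leq Y$.

\smallskip
\textbf{Step 3: Recurrence.}
As $\eta_1$ is much larger than $N^{-1/2}$, the Erd\H{o}s--Tur\'an inequality gives a positive integer $h\ll1/\eta_1$ with $|\E_{|u|\leq Y}e(h\theta D(u))|\gg\eta_1^2$. By Lemma \ref{L:weyl}, there is a positive integer $q\lesssim\eta^{-O(1)}$ such that
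$$q\theta\equiv\tau\pmod1,\qquad|\tau|\lesssim\eta^{-O(1)}Y^{-2}.$$
We must improve this bound on $\tau$, and we may suppose that $\tau\neq0$. For each $u$ satisfying \eqref{eq:rec}, the real number $\tau D(u)$ lies within $O(qN^{-1/2})$ of an integer of size $\lesssim\eta^{-O(1)}$. By the pigeonhole principle, a proportion $\eta_2\gtrsim\eta^{O(1)}$ of the vectors $|u|\leq Y$ have $D(u)$ in a single interval of length $Z\ll qN^{-1/2}/|\tau|$.

Fix an integer vector $u_0$ with $D(u_0)\neq0$. The integer points of $[-Y,Y]^r$ are covered by $O(Y^{r-1})$ progressions with difference $u_0$. On each of them $D$ is a quadratic polynomial with leading coefficient $D(u_0)$, so it lies in the interval at $O(1+\sqrt Z)$ points. Thus $\eta_2\ll(1+\sqrt Z)/Y$. Since $N$ is large, this forces $Z\gg\eta_2^2Y^2$, and so
$$|\tau|\lesssim\eta^{-O(1)}N^{-1/2}Y^{-2}=\eta^{-O(1)}N^{-2}.$$
Hence $\theta$ is major, and Proposition \ref{prop:weyl} is proved. \qed

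\section{Concatenation}\label{S:concat}

Concatenation theorems were introduced by Tao and Ziegler \cite{TZ16}, and quantitative versions go back to Peluse and Prendiville \cite{PP19}. Proposition \ref{prop:concat} is a variant of the results of Kravitz, Kuca and Leng \cite{KKL24}, which were also used in \cite{GS24}. The doubling lemma below is taken from that line of work. We include the short proofs. In this section, implied constants may depend on $m,\ell,C$, and all measures are supported on integers of size $O(X)$.

\begin{lemma}\label{L:double}
Let $\nu_u$ be a probability measure and $\bxi_u$ a list of $m-1$ probability measures, both depending on a random variable $u$. Let $u'$ be an independent copy of $u$. For $f\in\CF_X$,
$$\Big(\E_u[f]_{\nu_u,\bxi_u}\Big)^{2^{2m-1}}\ll\E_{u,u'}[f]_{\nu_u*\nu_{u'},\bxi_u,\bxi_{u'}}.$$
\end{lemma}

\begin{proof}
Let $\bh$ be distributed according to the product of the measures $\widetilde\xi$ with $\xi\in\bxi_u$, and put
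$$\mathcal D_{u,h}(y):=\E_\bh\prod_{\omega\in\{0,1\}^{m-1}\setminus\{0\}}\CC^{\omega_1+\cdots+\omega_{m-1}}(\Delta_hf)(y+\omega\cdot\bh).$$
Then $[f]_{\nu_u,\bxi_u}=X^{-1}\sum_yf(y)\E_{h\sim\widetilde\nu_u}\overline{f(y+h)}\,\mathcal D_{u,h}(y)$. The Cauchy--Schwarz inequality in $y$ gives
\begin{equation}\label{eq:cs}
\Big(\E_u[f]_{\nu_u,\bxi_u}\Big)^2\leq\E_{u,u'}\ \E_{h\sim\widetilde\nu_u,\;h'\sim\widetilde\nu_{u'}}\frac1X\sum_y\phi(y)\,\mathcal D_{u,h}(y)\overline{\mathcal D_{u',h'}(y)},
\end{equation}
where $\phi(y):=\overline{f(y+h)}f(y+h')$ is a translate of $\Delta_{h-h'}f$. Observe that $h-h'$ has law $\widetilde{\nu_u*\nu_{u'}}$. If $m=1$, then $\mathcal D_{u,h}=1$ and we are done.

Let $m\geq2$. Expanding the two factors $\mathcal D$ introduces $2m-2$ differencing parameters. Write each one as $h_l^1-h_l^0$, with $h_l^0,h_l^1$ sampled from the corresponding measure in $\bxi_u$ or $\bxi_{u'}$, and substitute $y\mapsto y+\sum_lh_l^0$. The first factor becomes $\phi(y+\sum_lh_l^0)$, and every other factor omits at least one of the variables $h_l^0$. Fix $y$ and the $h_l^1$, and apply \eqref{eq:box}. Only $O(X)$ values of $y$ contribute, so H\"older's inequality gives
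$$\Big|\frac1X\sum_y\phi(y)\,\mathcal D_{u,h}(y)\overline{\mathcal D_{u',h'}(y)}\Big|^{2^{2m-2}}\ll[\phi]_{\bxi_u,\bxi_{u'}}=[\Delta_{h-h'}f]_{\bxi_u,\bxi_{u'}}.$$
Insert this into \eqref{eq:cs} and use H\"older's inequality once more.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:concat}]
We induct on $m$. Write $\bxi_u:=(\nu_{2,u},\ldots,\nu_{m,u})$ and $\alpha:=\E_u[f]_{\nu_{1,u},\bxi_u}$, and assume that $\alpha>0$. Let $u_1,\ldots,u_\ell$ be independent copies of $u$, and put $\nu:=\nu_{1,u_1}*\cdots*\nu_{1,u_\ell}$. Applying Lemma \ref{L:double} $\log_2\ell$ times gives
$$\alpha_1:=\E_{u_1,\ldots,u_\ell}[f]_{\nu,\bxi_{u_1},\ldots,\bxi_{u_\ell}}\gg\alpha^{O(1)}.$$
By Parseval's identity and \eqref{eq:moment}, we have $\E\|\nu\|_2^2\leq D/X$. Also $\widetilde\nu\leq\|\nu\|_2^2$ pointwise. Markov's inequality shows that $\widetilde\nu\leq2D/(\alpha_1X)$ pointwise outside an event of probability at most $\alpha_1/2$. Discarding this event, we get
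\begin{equation}\label{eq:flat}
\frac1X\sum_h\E_{u_1,\ldots,u_\ell}\big|[\Delta_hf]_{\bxi_{u_1},\ldots,\bxi_{u_\ell}}\big|\geq\frac{\alpha_1^2}{4D}.
\end{equation}
Only $|h|<X$ contribute. If $m=1$, the left-hand side is $X^{-2}\sum_h|\sum_y\Delta_hf(y)|\leq(2[f]_2)^{1/2}$, and we are done.

If $m\geq2$, the absolute values in \eqref{eq:flat} are redundant. The induction hypothesis provides $t_0,C_1$ such that
\begin{equation}\label{eq:ind}
\Big(\E_u[g]_{\bxi_u}\Big)^{C_1}\leq C_1D^{C_1}[g]_{t_0}\qquad\text{for all }g\in\CF_X.
\end{equation}
For $0\leq l\leq\ell$, set
$$T_l:=X^{-1-lt_0}\sum_{\bh\in\Z^{1+lt_0}}\E_{u_{l+1},\ldots,u_\ell}[\Delta_\bh f]_{\bxi_{u_{l+1}},\ldots,\bxi_{u_\ell}}.$$
Let $l<\ell$, and expand the derivatives belonging to $\bxi_{u_{l+2}},\ldots,\bxi_{u_\ell}$. This expresses $T_l$ as an integral of $\E_u[g]_{\bxi_u}$ over iterated derivatives $g$ of $f$, against a positive measure of mass $O(1)$. The integral of $[g]_{t_0}$ against the same measure is $T_{l+1}$. So \eqref{eq:ind} and H\"older's inequality give $T_l^{C_1}\ll D^{C_1}T_{l+1}$. Since $T_0$ is the left-hand side of \eqref{eq:flat} and $T_\ell=[f]_{1+\ell t_0}$, the proposition follows.
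\end{proof}

\section{Finishing the argument}\label{S:finish}

The main term comes from the following lemma, proved in Appendix \ref{A:model}.

\begin{lemma}\label{L:model}
Let $F_1,\ldots,F_k\in\Z[x_1,\ldots,x_n]$ be nonconstant and pairwise coprime over $\Q$, and suppose that each has $p^{n-1}+O(p^{n-2})$ zeros in $\F_p^n$. Let $X_i=C_0N^{\deg F_i}$. Then $\prod_p\gamma_p$ converges absolutely, and \eqref{eq:BH} holds with each $\Lambda(F_i(x))$ replaced by $\Lambda^\sharp_{X_i}(F_i(x))$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $N$ is a large integer. We first check the hypotheses of Lemma \ref{L:model}. The entries of $a_i$ have no nonconstant common factor, since the leading form of such a factor would be a proper divisor of $G_i$. Hence $F_i$ is irreducible over $\Q$, and the variety $a_i(u)=0$ is empty or has codimension at least $2$. That variety has $O(p^{r-2})$ points over $\F_p$. For every other $u\in\F_p^r$, exactly $p^{s-1}$ vectors $w$ solve $F_i(u,w)=0$. This gives the required count. The $F_i$ are pairwise non-proportional because the $G_i$ are, so they are pairwise coprime.

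Now write $\Lambda_i^\sharp:=\Lambda^\sharp_{X_i}$ and telescope:
$$\prod_{i}\Lambda(F_i)-\prod_i\Lambda_i^\sharp(F_i)=\sum_{i=1}^k(\Lambda-\Lambda^\sharp_i)(F_i)\prod_{j<i}\Lambda^\sharp_j(F_j)\prod_{j>i}\Lambda(F_j).$$
After restriction to $[-X_j,X_j]$ and division by $O(\log N)$, all the functions here are $1$-bounded. Suppose that the $i$-th term, summed over $\CK$, exceeds $N^n(\log N)^{-A}$ in absolute value. Theorem \ref{thm:inverse} then gives
$$\|(\Lambda-\Lambda_i^\sharp)1_{[-X_i,X_i]}\|_{U^t}^{2^t}\gg(\log N)^{-O_A(1)}X_i^{t+1}.$$
For large $N$, this contradicts Theorem \ref{thm:leng}. Lemma \ref{L:model} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bilinear}]
The forms $B_i$ together with any of the $w_l$ make up a regular block-linear system. So do the $B_i$ together with any of the $u_l$, once the roles of $u$ and $w$ are exchanged. The whole list satisfies the hypotheses of Lemma \ref{L:model}, and we telescope as before. When the factor $\Lambda-\Lambda^\sharp$ is evaluated at some $B_i$ or $w_l$, we apply Theorem \ref{thm:inverse} to the first system, with the weights on the coordinates of $u$ absorbed into $f_0$. When it is evaluated at some $u_l$, we use the second system in the same way.
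\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chowla}]
Combine Theorem \ref{thm:inverse}, taking $\delta=(\log N)^{-A}$, with the bound for $\mu$ in Theorem \ref{thm:leng}.
\end{proof}

The unweighted form of the conjecture follows as well. By Lemma \ref{L:collision} and the Cauchy--Schwarz inequality, the proportion of $x\in[-N,N]^n$ for which $|F_i(x)|$ is a proper prime power is $O(N^{-1/5})$. Let $\CB$ be a compact box on which the leading forms of all the $F_i$ are positive. Then $\log F_i=d_i\log N+O(1)$ on $N\CB$ for large $N$, and so the number of integer points of $N\CB$ at which $F_1,\ldots,F_k$ are all prime is
$$\Big(\frac{\vol(\CB)}{d_1\cdots d_k}\prod_p\gamma_p+o(1)\Big)\frac{N^n}{(\log N)^k}.$$

\appendix

\section{Exponential sum estimates}\label{A:weyl}

\begin{proof}[Proof of Lemma \ref{L:weyl}]
The conclusion is trivial if $M\ll\eta^{-O(1)}$. Otherwise, cover $\CK$ by cubes of side about $c\eta M$, for a small constant $c$, and discard those that meet its boundary. On some remaining cube, the average of $e(\phi)$ has modulus $\gg\eta$. The multiparameter Weyl inequality, which is the case of the circle and equal side lengths in \cite[Theorem 8.6]{GT12}, gives the conclusion for $\phi(x_0+\cdot)$, where $x_0$ is a corner of the cube. Since $|x_0|\leq M$, the binomial theorem transfers it to $\phi$.
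\end{proof}

\begin{proof}[Proof of Lemma \ref{L:shrink}]
This is the argument of \cite[Lemmas 2.1--2.4]{Bir62}, with the logarithms kept. Put $M_1:=2M+1$. Differencing $d-1$ times and summing the geometric series gives
$$W_M(G)^{2^{d-1}}\ll M^{-nd}\sum_{|\bh|<M_1}\prod_{l=1}^n\min\big(M_1,\|G^{(l)}(\bh)+\phi_l(\bh)\|^{-1}\big),$$
where in fact $\phi_l=0$: after $d-1$ differencings, the terms of degree less than $d$ no longer depend on $x$. By the usual pigeonhole argument in $h_{d-1}$, the right-hand side is
$$\ll(\log3M)^nM^{-n(d-1)}\#\{|\bh|<M_1:\|G^{(l)}(\bh)\|<1/M_1\text{ for all }l\}.$$
Davenport's shrinking lemma \cite[Lemma 12.6]{Dav05} concerns real linear forms $L_1,\ldots,L_n$ with a symmetric matrix, a real $a>1$, and the number $\mathcal N(Z)$ of $h\in\Z^n$ with $|h|<Za$ and $\|L_l(h)\|<Z/a$ for all $l$. It states that $\mathcal N(Z_2)\ll(Z_2/Z_1)^n\mathcal N(Z_1)$ for $0<Z_1\leq Z_2\leq1$. Apply it to $h_1,\ldots,h_{d-1}$ in turn, with $Z_1/Z_2=Y/M_1$. Each application shortens one range from $M_1$ to $Y$, multiplies the tolerance by $Y/M_1$, and costs a factor $O((M/Y)^n)$.
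\end{proof}

\begin{proof}[Proof of Lemma \ref{L:birch}]
Let $Y:=CQ^{1/(d-1)}$ for a large constant $C$. Then $Y\geq1$, because $W_M\ll1$. If $Y>M$, then $Q\gg M^{d-1}\geq M$, and Dirichlet's theorem supplies $q\leq M^{d-1}$ with $\|q\beta\|\leq M^{1-d}\ll QM^{-d}$.

Suppose that $Y\leq M$. The equations $G^{(1)}(\bh)=\cdots=G^{(n)}(\bh)=0$ define a cone that meets the diagonal in a copy of $\{\nabla G=0\}$. So this cone has dimension at most $n(d-1)-\mathfrak r(G)$, and it contains $O(Y^{n(d-1)-\mathfrak r(G)})$ integer points with $|\bh|\leq Y$ (cf.\ \cite[Section 3]{Bir62}). By the choice of $Y$, this is fewer than the number of points provided by Lemma \ref{L:shrink} for the form $\beta G$. Hence one of the latter has $q:=|G^{(l)}(\bh)|\neq0$ for some $l$. Then $q\ll Y^{d-1}\ll Q$ and $\|q\beta\|\ll QM^{-d}$. Summing the lengths of the resulting arcs gives \eqref{eq:level}.
\end{proof}

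\section{The Cram\'er model}\label{A:model}

\begin{proof}[Proof of Lemma \ref{L:model}]
Two coprime polynomials have $O(p^{n-2})$ common zeros in $\F_p^n$. So for $I\subseteq\{1,\ldots,k\}$, the zero set of $\prod_{i\in I}F_i$ has density $|I|/p+O(p^{-2})$. In particular $\gamma_p=1+O(p^{-2})$, and the product converges absolutely.

Let $N$ be large. Put $I_p:=\{i:p<z(X_i)\}$, let $\Omega_p\subseteq\F_p^n$ be the zero set of $\prod_{i\in I_p}F_i$, and let $g(p):=|\Omega_p|/p^n$. The sum to be evaluated is
\begin{equation}\label{eq:sift}
\prod_p\Big(1-\frac1p\Big)^{-|I_p|}\cdot\#\{x\in\CK\cap\Z^n:x\bmod p\notin\Omega_p\text{ for all }p\}.
\end{equation}
If $g(p)=1$ for some $p$, then $\gamma_p=0$ and \eqref{eq:sift} vanishes too. So assume otherwise, and extend $g$ multiplicatively. For squarefree $m\leq N^{1/4}$, the number of $x\in\CK\cap\Z^n$ with $x\bmod p\in\Omega_p$ for all $p\mid m$ is $g(m)\vol(\CK)+O(mN^{n-1})$.

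This is a sieve problem of bounded dimension, with level $N^{1/4}$ and sifting range $\max_iz(X_i)=\exp(O((\log N)^{1/10}))$. By the fundamental lemma of the sieve \cite[Section 6.4]{IK04}, the count in \eqref{eq:sift} equals
$$\vol(\CK)\prod_p(1-g(p))\Big(1+O\big(e^{-\sqrt{\log N}}\big)\Big)+O(N^{n-1/2}).$$
The first product in \eqref{eq:sift} is $O((\log N)^k)$. Finally, $(1-1/p)^{-|I_p|}(1-g(p))$ equals $\gamma_p$ for $p<\min_iz(X_i)$, and it is $1+O(p^{-2})$ for every $p$. Since $\min_iz(X_i)$ exceeds any power of $\log N$, the lemma follows.
\end{proof}

\end{document}
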